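\documentclass[draftcls,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}{Conjecture}
\newtheorem{const}{Construction}
\newtheorem{defn}{Definition}
\newtheorem{note}{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ul}{\underline}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}

\title{Locally Recoverable Codes of Large Girth Beyond the Design Rate: A Rate Bound and Constructions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A standard way to make a locally recoverable code handle many erasures is to place its local parity checks on a graph of large girth. Treating the checks as linearly independent gives a lower bound on the rate, called the design rate. When each symbol lies in two checks, the rate is known to approach the design rate as the girth grows. We show that with more checks per symbol, or with stronger local codes, this is far from true.

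We construct explicit binary codes with fixed locality $r$, fixed availability $t$ and girth logarithmic in the block length, whose rate is arbitrarily close to $1$. Here $t$ can exceed any prescribed power of $r$, so the design rate is as negative as we please. Next we consider codes on a bipartite graph of degree $Q$, with MDS local codes of rates $\rho_1,\rho_2$ on the two sides. Their design rate is $\rho_1+\rho_2-1$. We bound their rate by $\rho_1\rho_2+O(Q^{-1/2})$ and, for every square prime power $Q\ge25$, give a construction on expanders of logarithmic girth that matches the bound up to $O(Q^{-1/2})$. These codes recover sequentially from a fraction $(1-\rho_1)(1-\rho_2)-O(Q^{-1/6})$ of erasures.

Both constructions rest on one elementary extension theorem for functions of low degree along lines. As a consequence, the L\"uck approximation conjecture is false in every positive characteristic, already for free groups.
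\end{abstract}

\section{Introduction}\label{sec:intro}

A distributed storage system spreads a codeword over many nodes and must rebuild lost nodes cheaply. A locally recoverable code (LRC) \cite{GHSY} allows a lost symbol to be rebuilt from at most $r$ others. To survive several simultaneous losses, each symbol is placed in several local parity checks. A common way to keep these checks from being blocked together is to require that they form a graph without short cycles.

The price is paid in storage overhead. Counting each check as an independent constraint gives the \emph{design rate}, and a code does better only if there are linear dependencies among its checks. In the familiar examples, such as product codes and finite-geometry codes, the dependencies come with a great many short cycles. This paper asks whether the design rate is all that remains once short cycles are forbidden. For two checks per symbol, the results of Balaji, Kini and Kumar \cite{BKK} show that it essentially is. We show that in general it is not.

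\subsection{Background on LRC for Multiple Erasures}

Three classes of codes will be used.

\noindent\emph{LRC with Sequential Recovery:} A code recovers sequentially from $e$ erasures with locality $r$ if any $e$ or fewer erased symbols can be restored one at a time, each from at most $r$ symbols that are unerased or already restored \cite{PLK,BKK}.

\noindent\emph{Availability Codes:} A code has locality $r$ and availability $t$ if each symbol has $t$ disjoint recovery sets of size at most $r$. The availability is \emph{strict} \cite{BK,KC} if the code is the null space of a parity-check (p-c) matrix $H$ with row weight $r+1$ and column weight $t$, in which two rows share at most one nonzero position. The \emph{Tanner graph} joins each row of $H$ to the columns in its support. At block length $n$ there are $nt/(r+1)$ rows, so the design rate is
\begin{equation}\label{eq:design1}
1-\frac{t}{r+1}.
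\end{equation}

\noindent\emph{Codes with Two Local Codes per Symbol:} Let $\cG$ be a simple $Q$-regular bipartite graph whose $n$ edges carry the code symbols. We call a code an \emph{$(r_1,r_2)$-code on $\cG$} if any $r_1$ of the symbols at a left vertex, and any $r_2$ of the symbols at a right vertex, determine all the symbols at that vertex. We write $\rho_i=r_i/Q$. The main example is the Tanner code \cite{Tanner}, which consists of all words whose restrictions to the left and right vertices lie in given $[Q,r_1]$ and $[Q,r_2]$ maximum distance separable (MDS) codes. Its design rate is
\begin{equation}\label{eq:design2}
\rho_1+\rho_2-1 .
\end{equation}

\subsection{Overview of Results}

\begin{enumerate}
\item \emph{Availability codes} (Theorem~\ref{thm:avail}). Fix a prime $p$ and an odd integer $m\ge1$, and let $Q$ be a large even power of $p$. We construct an infinite family of codes over $\F_p$ with locality $r=Q-1$, strict availability $t=Q^m$, Tanner girth greater than $\frac12\log_t n$, and rate at least $1-2Q^{-c}$, where $c=c(p,m)>0$. The design rate is $1-Q^{m-1}\le0$.

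\item \emph{A rate bound and a matching construction} (Theorems~\ref{thm:upper} and~\ref{thm:match}). Every $(r_1,r_2)$-code has rate at most $\rho_1\rho_2+\frac1{4\sqrt Q}$. For every square prime power $Q\ge25$ we construct Tanner codes with Reed--Solomon (RS) local codes, on graphs of logarithmic girth, of rate at least $\rho_1\rho_2-\frac{20}{\sqrt Q}$. For large $Q$ they have nearly the rate and the relative erasure tolerance of a product code, but their block length is unbounded while their locality is fixed.

\item \emph{L\"uck approximation} (Theorem~\ref{thm:luck}). For every prime $p$ there is a square matrix over the group ring of a free group whose normalized $\F_p$-rank tends to $1$ along one residual chain of subgroups and stays as close to $0$ as we wish along another. This disproves Conjecture~\ref{conj:luck} below in every positive characteristic.
\end{enumerate}

Section~\ref{sec:background} reviews earlier work and Section~\ref{sec:examples} gives two examples. The upper bound is in Section~\ref{sec:upper}. Section~\ref{sec:ext} proves the extension theorem on which all our lower bounds on rate depend. The constructions are in Sections~\ref{sec:avail} and~\ref{sec:match}, and the counterexample is in Section~\ref{sec:luck}.

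\section{Background on Rate at Large Girth}\label{sec:background}

\paragraph{Two Checks per Symbol} For $t=2$, the symbols are the edges of an $(r+1)$-regular graph and the checks are its vertices. Girth greater than $e$ gives sequential recovery from $e$ erasures \cite{RMV}. It is shown in \cite{BKK} that the binary code of a connected regular graph has rate exactly $\frac{r-1}{r+1}+\frac1n$. The same paper determines, for $r\ge3$, the largest rate of any linear code with sequential recovery from $e$ erasures. That rate tends to $\frac{r-1}{r+1}$ as $e$ grows, which is \eqref{eq:design1} with $t=2$.

\paragraph{Three or More Checks per Symbol} The rate of an availability code is at most $\prod_{i=1}^t(1+\frac1{ir})^{-1}$ \cite{TBF}. Sharper bounds for strict availability are in \cite{BK,KC}. Rate $\frac r{r+t}$ is always achievable \cite{WZL}, and the lifted codes of Guo, Kopparty and Sudan \cite{GKS} have rate near $1$ when $t$ is a power of $r$. The Tanner graphs of these codes have girth $6$. We know of no earlier family with fixed $(r,t)$ and unbounded girth whose rate stays bounded away from $\max\{0,1-\frac t{r+1}\}$.

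\paragraph{Stronger Local Codes} The usual analysis of expander codes \cite{SS,Zemor} takes its rate from \eqref{eq:design2}, and so says nothing when $\rho_1+\rho_2\le1$. This range matters because products of RS codewords remain in a nontrivial RS code only at low rate. Dinur, Liu and Zhang \cite{DLZ} study RS local codes on coset complexes, where the same difficulty arises. Kopparty and Tamo \cite{KT} obtain positive rate for every local rate, on graphs whose degree grows with the block length. Good multiplicative locally testable codes on coset complexes are announced in the very recent preprint \cite{MLTC}. We have not compared its methods with ours, and we claim no priority for the existence of good low-density codes with a multiplication property.

\paragraph{The Approximation Conjecture} The belief that the rank of a sparse matrix is determined by its local structure has a precise form in group theory. A \emph{residual chain} in a group $\Gamma$ is a decreasing sequence of finite-index normal subgroups with trivial intersection. Let $M$ be a matrix over a group algebra $\F[\Gamma]$, and let $\Lambda$ be a finite-index normal subgroup. Replacing each group element by its permutation matrix on $\Gamma/\Lambda$ gives a matrix over $\F$. Let $\rk_\Lambda(M)$ be its rank divided by $[\Gamma:\Lambda]$.

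\begin{conj}[L\"uck approximation over $\F$; see \cite{Jaikin,LuckSurvey}]\label{conj:luck}
For every residual chain $(\Lambda_j)$, the sequence $\rk_{\Lambda_j}(M)$ converges, and its limit does not depend on the chain.
\end{conj}

L\"uck proved this over $\mathbb Q$ \cite{Luck}. It is known in characteristic zero, and for amenable groups over every field; see \cite{Jaikin}. In characteristic $p$, convergence is known when all the indices are powers of $p$ \cite{BLLS}.

Throughout the paper, $p$ is a prime and $\K$ is an algebraic closure of $\F_p$. Except in Section~\ref{sec:upper}, we take $q=p^s$ and $Q=q^2$, and we write $\bar y=y^q$ for $y\in\F_Q$. For odd $m$ we have $\F_{Q^m}=\F_{q^m}\otimes_{\F_q}\F_Q$, and the bar extends to the automorphism of $\F_{Q^m}$ that fixes $\F_{q^m}$. It acts on matrices entrywise.

\section{Illustrative Examples}\label{sec:examples}

\subsection{A Binary Code with as Many Checks as Symbols}

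Let $q=32$ and $Q=1024$. Index the symbols by the sequences $(w_1,\dots,w_j)$ of $2\times2$ matrices over $\F_Q$, and put $w_0=I$. For $\omega\in\F_Q$ let
\begin{equation}\label{eq:M}
M_\omega=\begin{pmatrix}-\bar\omega\\1\end{pmatrix}\begin{pmatrix}1&\omega\end{pmatrix}.
\end{equation}
For each $\omega$, the symbols are partitioned into the lines
\[
\bigl\{(w_1+y\bar w_0M_\omega,\ \dots,\ w_j+y\bar w_{j-1}M_\omega)\ :\ y\in\F_Q\bigr\}.
\]
Require the bits on every line to sum to zero. The p-c matrix is square, with all row and column weights equal to $1024$, so the design rate is $0$. The Tanner graph has girth at least $2j+2$. Yet the rate exceeds $1/800$ for every $j$ (Remark~\ref{rem:small}). If $32$ is replaced by larger powers of $2$, the rate tends to $1$, uniformly in $j$.

\subsection{Local Codes of Rate $1/4$}

Let $q=2^{18}$ and $r_1=r_2=Q/4$, so that the design rate \eqref{eq:design2} is $-\frac12$. Construction~\ref{con:match} gives arbitrarily long codes of rate above $0.0624$ that recover sequentially from any $0.48n$ erasures. By Theorem~\ref{thm:upper}, no $(r_1,r_2)$-code on any simple $Q$-regular bipartite graph has rate above $0.0626$.

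\section{An Upper Bound on the Rate with Two Local Codes per Symbol}\label{sec:upper}

The bound holds for every degree $Q$, every finite alphabet and every code, linear or not. Like the bound of \cite{TBF}, it is proved by choosing at random a set of symbols that determines the codeword.

\begin{thm}[Rate bound]\label{thm:upper}
An $(r_1,r_2)$-code on a simple $Q$-regular bipartite graph has rate at most
\[
\rho_1\rho_2+\frac1{4\sqrt Q}.
\]
\end{thm}

\begin{proof}
Select each of the $n/Q$ left vertices independently with probability $\rho_2$, and read $r_1$ symbols at each selected vertex. On average this reads $\rho_1\rho_2n$ symbols, and it determines all the symbols at the selected vertices.

Since the graph is simple, the number $Z$ of symbols now known at a given right vertex is binomial, with mean $r_2$ and variance at most $Q/4$. Reading $\max\{r_2-Z,0\}$ further symbols determines all the symbols at that vertex. The mean of this number is half the mean of $|Z-r_2|$, so it is at most $\sqrt Q/4$. Doing this at every right vertex determines the codeword. Hence some set of at most $(\rho_1\rho_2+\frac1{4\sqrt Q})n$ coordinates determines every codeword.
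\end{proof}

The product code, on the complete bipartite graph, has rate $\rho_1\rho_2$. But its length is only $Q^2$, and taking disjoint copies increases neither the girth nor the number of correctable erasures.

\section{An Extension Theorem for Functions of Low Degree Along Lines}\label{sec:ext}

Let $\cA$ be a finite associative $\F_q$-algebra with identity, and let $V\subseteq\cA$ be a subspace of dimension $B$. Fix bases of $\cA$ and of $V$. Tensor products are over $\F_q$.

If $R$ is a commutative $\F_q$-algebra, the elements of $\cA\otimes R$ have coordinates in $R$. Raising all the coordinates to the $q$th power is a ring endomorphism $\sigma$ of $\cA\otimes R$. It commutes with homomorphisms of $\F_q$-algebras $R\to R'$, such as substitutions in polynomial rings. On $\cA_Q=\cA\otimes\F_Q$ it is an involution, which we also write as a bar. For $x\in V\otimes R$, let $\ul x=(x_1,\dots,x_B)$ be its coordinate vector in the basis of $V$. We write $\ul x^a=\prod_bx_b^{a_b}$ and $|a|=\sum_ba_b$.

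\begin{defn}\label{def:dir}
A \emph{direction} is an element $N\in V\otimes\F_Q$ with $\bar NN=0$. For $y\in\F_Q$, the \emph{move} by $y$ in direction $N$ is the following map of $V\times\cA_Q$ to itself:
\begin{equation}\label{eq:move}
(x,w)\ \longmapsto\ (x+yN+\bar y\bar N,\ \ w+y\bar wN).
\end{equation}
A $\K$-valued function $F$ has \emph{degree at most $d$ along $N$} if, for every $(x,w)$ in its domain, its value at the right side of \eqref{eq:move} is given by a polynomial in $y$ of degree at most $d$.
\end{defn}

Since $\bar NN=0$, a move does not change $\bar wN$. So the moves in one direction form an action of the additive group of $\F_Q$, whose orbits we call \emph{lines}. A general function has degree up to $q^2-1$ along a line. The point of the next theorem is that its degree bound is linear in $q$ and does not depend on the size of $\cA$.

\begin{thm}[Extension theorem]\label{thm:ext}
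Let $q\ge5$ and $x^\circ\in V$. For every $\varphi:\cA_Q\to\K$ there is a function $F:V\times\cA_Q\to\K$, of degree at most $5Bq$ along every direction, with $F(x^\circ,w)=\varphi(w)$ for all $w$.
\end{thm}

\begin{proof}
The proof has three steps. We first show that all the lines satisfy a single equation involving $\sigma$, whose coefficients have degree at most $2$ in $x$. We then use this equation to define $F$, and finally we bound the degree of $F$.

\emph{Step 1: One equation for all the lines.} Put
\[
g(x,w)=\bigl(\sigma(w)-wx,\ \ w\bigr),\qquad
A(x)=\begin{pmatrix}-x&1\\1-x^2&x\end{pmatrix}.
\]
These are a row vector and a matrix with entries in the algebra. Direct multiplication gives $A(x)^2=I$ and
\[
g(x,w)A(x)=\bigl(w-\sigma(w)x,\ \ \sigma(w)\bigr).
\]
Hence $\sigma(g)=gA(x)$ holds if and only if
\begin{equation}\label{eq:tower}
\sigma^2(w)-w=\sigma(w)\,(\sigma(x)-x).
\end{equation}
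Given a point $(x,w)\in V\times\cA_Q$, a direction $N$ and an indeterminate $Y$, put
\[
x(Y)=x+YN+Y^q\bar N,\qquad w(Y)=w+Y\bar wN,\qquad g(Y)=g(x(Y),w(Y)).
\]
Setting $Y=y\in\F_Q$ gives the move \eqref{eq:move}. The coordinates of $x(Y)$ have degree at most $q$, and those of $g(Y)$ have degree at most $q+1$. We have
\begin{gather*}
\sigma(x(Y))-x(Y)=(Y^Q-Y)N,\qquad \sigma(w(Y))=\bar w+Y^qw\bar N,\\
\sigma^2(w(Y))-w(Y)=(Y^Q-Y)\bar wN.
\end{gather*}
As $\bar NN=0$, equation \eqref{eq:tower} holds identically in $Y$. Iterating it gives, for every $\nu\ge1$,
\begin{equation}\label{eq:iterate}
\sigma^\nu(g(Y))=g(Y)A_\nu(x(Y)),\qquad\text{where } A_\nu=A\,\sigma(A)\cdots\sigma^{\nu-1}(A).
\end{equation}
Taking $N=0$ gives the same identity at every point of $V\times\cA_Q$. Each factor of $A_\nu$ is its own inverse, so $A_\nu^{-1}$ is also polynomial in the coordinates of $x$.

\emph{Step 2: Definition of $F$.} By linearity we may assume that $\varphi$ takes only the values $0$ and $1$. Choose a polynomial $f$ over $\K$, in the coordinates of a row vector of length two over the algebra, such that $f(v,w)=\varphi(w)$ for all $v,w\in\cA_Q$. Let $\Delta$ bound its total degree. Then choose $\nu\ge1$ so large that
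\[
P:=q^\nu>(q+1)\Delta .
\]
Let $G$ be a row vector, and let $X$ and $S$ be elements of $V$, whose coordinates are all independent indeterminates. Consider the polynomial
\[
\Phi(G,X)=f\bigl(G\,A_\nu(X)^{-1}\bigr).
\]
Expand $\Phi$ in the monomials $(\ul X-\ul x^\circ)^c$, with coefficients that are polynomials in $G$. Let $\Phi^*$ be the sum of the terms in which all $B$ entries of $c$ are divisible by $P$. Using the unique $P$th root in $\K$, define
\[
F(x,w)=\Phi^*\bigl(\sigma^\nu(g(x,w)),\,x\bigr)^{1/P}.
\]
The polynomials $\Phi^*$ and $\Phi$ agree at $X=x^\circ$. So \eqref{eq:iterate} gives $F(x^\circ,w)=\varphi(w)^{1/P}=\varphi(w)$.

Now fix a point and a direction, and put
\[
\Psi(Y)=\Phi^*\bigl(\sigma^\nu(g(Y)),\,x(Y)\bigr)\in\K[Y].
\]
The coordinates of $\sigma^\nu(g(Y))$ are $P$th powers, and so are the monomials retained in $\Phi^*$. Therefore $\Psi=\psi^P$ for some $\psi\in\K[Y]$, and the values of $F$ along the line are $\psi(y)$, $y\in\F_Q$. It remains to bound the degree of $\Psi$.

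\emph{Step 3: The degree bound.} Let $[\ul S^a]$ denote the coefficient of $\ul S^a$. We claim that
\begin{equation}\label{eq:taylor}
\Phi^*(G,X)=\sum_{a\in\{0,\dots,P-1\}^B}(\ul x^\circ-\ul X)^a\,[\ul S^a]\,\Phi(G,X+S).
\end{equation}
Indeed, the operation on the right multiplies the monomial $(\ul X-\ul x^\circ)^c$ by
\[
\prod_{b=1}^B\ \sum_{i=0}^{P-1}(-1)^i\binom{c_b}{i}.
\]
By Lucas' theorem, $c_b$ may be replaced here by its remainder modulo $P$. The $b$th factor is then $1$ if $P$ divides $c_b$ and $0$ otherwise. This proves \eqref{eq:taylor}.

Put $\Theta_\nu(X,S)=A_\nu(X)A_\nu(X+S)^{-1}$. From \eqref{eq:iterate} and \eqref{eq:taylor},
\begin{equation}\label{eq:Psi}
\Psi(Y)=\sum_{a\in\{0,\dots,P-1\}^B}(\ul x^\circ-\ul x(Y))^a\,[\ul S^a]\,f\bigl(g(Y)\,\Theta_\nu(x(Y),S)\bigr).
\end{equation}
Give the monomial $\ul X^c\ul S^a$ the weight $|c|-4|a|$. We show by induction on $\nu$ that every monomial of $\Theta_\nu-I$ has weight at most $-1$.

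The matrix $\Theta_1-I=A(X)A(X+S)-I$ has total degree at most $4$ and vanishes at $S=0$. So its monomials have weight at most $3-4=-1$. Since $A_{\nu+1}=A\,\sigma(A_\nu)$, we have
\[
\Theta_{\nu+1}-I=(\Theta_1-I)+A(X)\,\sigma(\Theta_\nu-I)\,A(X+S).
\]
The monomials of $A(X)$ and $A(X+S)$ have weight at most $2$, and $\sigma$ multiplies weights by $q$. So the monomials of the last term have weight at most $4-q\le-1$. This completes the induction.

Thus every monomial of $\Theta_\nu$ has weight at most $0$, a property preserved by sums and products. It follows that $[\ul S^a]f(G\,\Theta_\nu(X,S))$ has degree at most $4|a|$ in $X$. Its degree in $G$ is at most $\Delta$. The term of index $a$ in \eqref{eq:Psi} therefore has degree at most
\[
q|a|+4q|a|+(q+1)\Delta\ <\ 5BqP+P .
\]
Hence $\deg\psi\le5Bq$.
\end{proof}

\begin{cor}[A basis adapted to the lines]\label{cor:basis}
Let $q\ge5$. Let $\Omega\subseteq V\times\cA_Q$ be closed under the moves in directions $N_1,\dots,N_t$, and suppose that for every $x\in V$ the fibre $\Omega\cap(\{x\}\times\cA_Q)$ has the same size $D$. Then there are functions $F_1,\dots,F_D:\Omega\to\K$, of degree at most $5Bq$ along each $N_i$, such that
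\[
\bigl\{\ul x^aF_k\ :\ a\in\{0,\dots,q-1\}^B,\ 1\le k\le D\bigr\}
\]
is a basis of $\K^\Omega$.
\end{cor}

\begin{proof}
Let $\mathcal F$ be the space of functions on $\Omega$ of degree at most $5Bq$ along each $N_i$. By Theorem~\ref{thm:ext}, restriction from $\mathcal F$ to any one fibre is surjective. So for each fibre, the determinant of the values of $(F_1,\dots,F_D)$ on that fibre is a nonzero polynomial function on $\mathcal F^D$. Since $\K$ is infinite, some choice makes all these determinants nonzero at once. The products of these $F_k$ with the indicator functions of the fibres form a basis of $\K^\Omega$. Finally, the $q^B$ indicator functions span the same space as the $q^B$ monomials $\ul x^a$.
\end{proof}

\begin{note}[Origin of the ideas]
Equation \eqref{eq:tower} defines an unramified cover of affine $B$-space which contains all the lines. Its role is like that of the towers of curves used for algebraic-geometry codes \cite{GS}. We were led to it by Hilbert modular surfaces, whose supersingular locus at an inert prime is a configuration of projective lines \cite{BG}. The map $\Phi\mapsto(\Phi^*)^{1/P}$ is a Frobenius splitting in the sense of \cite{MR}. The induction in Step~3 is an analogue of Dwork's method of bounding Taylor coefficients through a Frobenius structure; see \cite{Kedlaya}. No result from these theories is used in the proofs.
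\end{note}

\section{Availability Codes of Large Girth with Rate Close to One}\label{sec:avail}

\begin{const}\label{con:avail}
Let $m$ be odd, let $\E=\F_{Q^m}$, and let $j\ge1$. Let $G_j$ be the group of twisted polynomials
\[
1+\tau w_1+\dots+\tau^jw_j,\qquad w_k\in\mathrm{Mat}_2(\E),
\]
multiplied according to the rules $c\,\tau=\tau\,\bar c$ and $\tau^{j+1}=0$. For $\omega\in\E$, define $M_\omega$ by \eqref{eq:M} and put
\[
H_\omega=\{1+\tau yM_\omega\ :\ y\in\F_Q\}.
\]
The code $\cC_j$ consists of the functions $G_j\to\F_p$ that sum to zero on every coset $gH_\omega$, for every $\omega\in\E$.
\end{const}

From \eqref{eq:M},
\begin{equation}\label{eq:MM}
\bar M_{\omega'}M_\omega=(\bar\omega'-\bar\omega)\begin{pmatrix}-\omega'\\1\end{pmatrix}\begin{pmatrix}1&\omega\end{pmatrix}.
\end{equation}
In particular $\bar M_\omega M_\omega=0$, so $H_\omega$ is a subgroup of order $Q$. The p-c matrix therefore has row weight $r+1=Q$ and column weight $t=Q^m$, and the block length is $n=t^{4j}$. In coordinates, the cosets are the lines displayed in Section~\ref{sec:examples}. Their triangular form resembles that of the graphs of Lazebnik and Ustimenko \cite{LU}.

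\begin{thm}\label{thm:avail}
Let $L$ be the least integer with $p^L\ge32m$, and let $q=p^s$ with $s\ge L$. For every $j\ge1$, the Tanner graph of $\cC_j$ has girth at least $2j+2$, and $\cC_j$ has rate at least $1-\varepsilon$, where
\begin{equation}\label{eq:eps}
\varepsilon=\bigl(1-p^{-4mL}\bigr)^{\lfloor s/L\rfloor}.
\end{equation}
In particular, $\varepsilon\le2Q^{-c}$ for a constant $c=c(p,m)>0$, and for $j\ge2$ the code has locality $Q-1$ and strict availability $Q^m$.
\end{thm}

\begin{proof}
\emph{Step 1: Girth.} A cycle of length $2\ell$ in the Tanner graph gives a relation
\[
(1+\tau y_1M_{\omega_1})\cdots(1+\tau y_\ell M_{\omega_\ell})=1
\]
in $G_j$, with all $y_i\ne0$ and $\omega_i\ne\omega_{i+1}$. Before truncation, the coefficient of $\tau^\ell$ on the left is a nonzero scalar times
\[
\cdots M_{\omega_{\ell-2}}\,\bar M_{\omega_{\ell-1}}\,M_{\omega_\ell},
\]
in which barred and unbarred factors alternate. Each factor has rank one. The product of any two adjacent factors is nonzero, by \eqref{eq:MM} or its conjugate. So the whole product is nonzero, and the relation forces $\ell\ge j+1$.

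\emph{Step 2: A basis.} In Section~\ref{sec:ext}, take
\[
\cA=\mathrm{Mat}_2(\F_{q^m})[T]/(T^{j+1}),\qquad V=T\cdot\mathrm{Mat}_2(\F_{q^m}),\qquad N_\omega=TM_\omega,
\]
where $T$ is central. Then $B=4m$, and each $N_\omega$ is a direction. Embed $G_j$ in $V\times\cA_Q$ by
\[
\sum_{k=0}^j\tau^kw_k\ \longmapsto\ \Bigl(T(w_1+\bar w_1),\ \sum_{k=0}^jT^kw_k\Bigr),\qquad w_0=I.
\]
Right multiplication by $1+\tau yM_\omega$ replaces $w_k$ by $w_k+y\bar w_{k-1}M_\omega$ for $k\ge1$. This is exactly the move by $y$ in direction $N_\omega$. The additive map $w_1\mapsto w_1+\bar w_1$ is onto $\mathrm{Mat}_2(\F_{q^m})$, so all the fibres have the same size. Corollary~\ref{cor:basis} now gives a basis $\{\ul x^aF_k\}$ of $\K^{G_j}$.

\emph{Step 3: Most basis functions satisfy all the checks.} We adapt the digit argument of \cite{GKS}. Call $a\in\{0,\dots,q-1\}^B$ \emph{good} if, for some $h\in\{L,2L,\dots,\lfloor s/L\rfloor L\}$, the base-$p$ digits in positions $h-L,\dots,h-1$ are zero in all $B$ entries of $a$. These blocks of positions are disjoint, so the fraction of vectors $a$ that are not good is exactly $\varepsilon$.

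Let $a$ be good, with $h$ as above. Then $a_b=a_b'+p^ha_b''$ with $0\le a_b'<p^{h-L}$. Along a line, each $x_b$ is an affine function of $Y$ and $Y^q$. Treat these two as separate variables while expanding $\ul x^a$. The result is a combination of monomials $Y^u(Y^q)^{c'+p^hc''}$ with
\[
0\le u<Bq,\qquad 0\le c'\le\sum_ba_b'<Bp^{h-L}\le p^h/8,
\]
where we used $p^L\ge8B$. The function $F_k$ has degree at most $5Bq$ along the line. So $\ul x^aF_k$ is a combination of monomials $Y^e$ with
\[
e=u'+qc'+qp^hc'',\qquad 0\le u'<6Bq,\qquad e\le Bq(q-1)+5Bq\le2B(Q-1).
\]

The sum $\sum_{y\in\F_Q}y^e$ vanishes unless $e=\kappa(Q-1)$ for an integer $\kappa\ge1$. Suppose that $e$ has this form. Then $\kappa\le2B$, and $e+\kappa=\kappa Q$ is divisible by $qp^h$. Hence $u'+qc'+\kappa$ is divisible by $qp^h$ as well. This is impossible, because
\[
0<u'+qc'+\kappa<7Bq+qp^h/8\le qp^h .
\]
Thus $\ul x^aF_k$ sums to zero on every line whenever $a$ is good.

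The null space of the p-c matrix over $\K$ therefore has dimension at least $(1-\varepsilon)n$. The matrix has entries in $\F_p$, so its null space over $\F_p$ has the same dimension.
\end{proof}

\begin{note}[Small parameters]\label{rem:small}
If $|a|\le q-1-5B$, then $\ul x^aF_k$ has degree at most $q(q-1)<Q-1$ along every line, and so satisfies all the checks. The rate is therefore also at least $\binom{q-1-4B}{B}q^{-B}$. For $m=1$ and $q=32$ this is $1365/2^{20}>1/800$.
\end{note}

\begin{note}[Positive design rate]
The transposed p-c matrix has the same rank and the same girth. For $j\ge2$ it defines a code with $r+1=Q^m$ and strict availability $t=Q$, whose rate is at least $1-\varepsilon\frac t{r+1}$. So even when $t$ is a small power of $r$, the redundancy at large girth can be an arbitrarily small fraction of that predicted by \eqref{eq:design1}.
\end{note}

\begin{note}[Limitations]
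The exponent $c$ given by \eqref{eq:eps} is very small, and we do not know its best value. The method needs large degrees. It does not decide whether the design rate can be exceeded at large girth when $t=3$.
\end{note}

\section{A Construction Matching the Rate Bound}\label{sec:match}

Write
\[
u_+(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad u_-(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix}.
\]

\begin{const}\label{con:match}
Let $j\ge3$ be odd, let $\zeta$ generate the field $\F_{q^j}$ over $\F_q$, and let $\E=\F_{Q^j}$. In the group $G=\F_q^2\times\SL_2(\E)$ put, for $y\in\F_Q$,
\[
h_1(y)=\bigl((y+\bar y,0),\ u_+(y)\bigr),\qquad h_2(y)=\bigl((0,y+\bar y),\ u_-(\zeta\bar y)\bigr).
\]
Let $H_i=h_i(\F_Q)$. The bipartite graph $\cG_j$ has the cosets $gH_1$ as its left vertices and the cosets $gH_2$ as its right vertices. Each $g\in G$ is an edge joining $gH_1$ to $gH_2$. For $1\le r_1,r_2\le Q$, the code $\cC_j(r_1,r_2)$ consists of the functions $F:G\to\F_Q$ such that, for all $g\in G$ and $i=1,2$, the map $y\mapsto F(gh_i(y))$ is a polynomial of degree less than $r_i$.
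\end{const}

This is a Tanner code with RS local codes on a $Q$-regular graph. Its length is $n=Q^{j+1}(Q^{2j}-1)$. The following properties of the graph are proved in the Appendix.

\begin{lem}\label{lem:graph}
The graph $\cG_j$ has girth at least $2j$. For fixed $q$ and all sufficiently large odd $j$, the second largest singular value $\lambda$ of its biadjacency matrix is at most $5Q^{5/6}$.
\end{lem}

\begin{thm}\label{thm:match}
Let $q\ge5$. For every odd $j\ge3$, the rate $R$ of $\cC_j(r_1,r_2)$ satisfies
\[
\rho_1\rho_2-\frac{20}{\sqrt Q}\ \le\ R\ \le\ \rho_1\rho_2+\frac1{4\sqrt Q}.
\]
For all sufficiently large odd $j$, the code recovers sequentially, with locality $\max\{r_1,r_2\}$, from any set of fewer than
\[
\bigl((1-\rho_1)(1-\rho_2)-5Q^{-1/6}\bigr)\,n
\]
erasures.
\end{thm}

\begin{proof}
\emph{Step 1: Rate.} The graph is simple by Lemma~\ref{lem:graph}, so the upper bound is Theorem~\ref{thm:upper}. For the lower bound, take $\cA=\mathrm{Mat}_2(\F_{q^j})$ and
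\[
N_1=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad N_2=\begin{pmatrix}0&0\\\zeta&0\end{pmatrix},\qquad V=\F_qN_1+\F_qN_2 .
\]
Then $B=2$ and $\bar N_iN_i=N_i^2=0$. Write an element of $\SL_2(\E)$ by its columns as $(c\,|\,c')$, and embed $G$ in $V\times\cA_Q$ by
\[
\bigl((x_1,x_2),\ (c\,|\,c')\bigr)\ \longmapsto\ \bigl(x_1N_1+x_2N_2,\ \ w\bigr),\qquad w=(\bar c\,|\,c').
\]
We have $\bar wN_1=(0\,|\,c)$ and $\bar wN_2=(\zeta\bar c'\,|\,0)$. So the move by $y$ in direction $N_1$ adds $yc$ to $c'$, and the move by $y$ in direction $N_2$ adds $\zeta\bar yc'$ to $c$. In each case it adds $y+\bar y$ to the corresponding $x_i$. These moves are right multiplication by $h_1(y)$ and $h_2(y)$. Every fibre has size $D=n/Q$.

Let $\{x_1^{a_1}x_2^{a_2}F_k\}$ be the basis given by Corollary~\ref{cor:basis}. Along $N_i$, the coordinate $x_i$ has degree $q$ and the other coordinate is constant. So the basis function has degree at most $q(a_i+10)$ along $N_i$, and it satisfies all the local constraints if $a_i<r_i/q-10$ for $i=1,2$. The constraints are defined over $\F_Q$, so their solution spaces over $\F_Q$ and over $\K$ have the same dimension. If both $\rho_i$ exceed $10/q$, it follows that
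\[
R\ge\Bigl(\rho_1-\frac{10}q\Bigr)\Bigl(\rho_2-\frac{10}q\Bigr)\ge\rho_1\rho_2-\frac{20}q .
\]
Otherwise $\rho_1\rho_2-20/q$ is negative and there is nothing to prove.

\emph{Step 2: Sequential recovery.} This is the usual expander-code argument \cite{SS,Zemor}. If a vertex on side $i$ has at least one and at most $Q-r_i$ erased symbols, one of them can be restored from $r_i$ known symbols. Suppose that the process stops at a nonempty set of $\eta n$ erased edges. Let these edges touch a fraction $s_i$ of the vertices on side $i$. Each such vertex has more than $Q-r_i$ erased edges, so $\eta\ge(1-\rho_i)s_i$.

Put $\delta=\sqrt{(1-\rho_1)(1-\rho_2)}$ and $\mu=\sqrt{s_1s_2}>0$. The expander mixing lemma gives
\[
\delta\mu\le\eta\le\mu^2+\frac\lambda Q\,\mu .
\]
Hence $\mu\ge\delta-\lambda/Q$ and $\eta\ge\delta^2-\lambda/Q$. Lemma~\ref{lem:graph} completes the proof.
\end{proof}

\begin{note}[Multiplication]
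The coordinatewise product of a word of $\cC_j(r_1,r_2)$ and a word of $\cC_j(r_1',r_2')$ lies in $\cC_j(r_1+r_1'-1,\,r_2+r_2'-1)$, provided that these parameters are at most $Q$. So for any fixed $\ell$, taking $\rho_1=\rho_2$ close to $1/(2\ell)$ and $Q$ large gives codes of constant rate and locality whose $\ell$-fold products have linear minimum distance.
\end{note}

\section{A Connection with L\"uck Approximation}\label{sec:luck}

Let $\cT$ be a connected regular Tanner graph, with $n$ symbols and $n$ checks. Its fundamental group $\Gamma$ is free. After a spanning tree is chosen, the edges outside the tree, directed from check to symbol, correspond to free generators of $\Gamma$. Label these edges by their generators and the tree edges by $1$. The labels form an $n\times n$ matrix $\tilde H$ over $\F_p[\Gamma]$.

A finite-index normal subgroup $\Lambda$ corresponds to a connected normal covering of $\cT$. The p-c matrix of this covering is obtained from $\tilde H$ by substituting permutation matrices on $\Gamma/\Lambda$. So the code of the covering has rate
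\begin{equation}\label{eq:dictionary}
1-\frac1n\rk_\Lambda(\tilde H).
\end{equation}
We first note that some coverings have rate close to the design rate, which here is $0$.

\begin{lem}\label{lem:abelian}
Let $\Gamma$ have rank $b$, and let $\ell\ge2$. The code of the covering that corresponds to $\Lambda=\Gamma^\ell[\Gamma,\Gamma]$ has rate at most $b/\ell$.
\end{lem}

\begin{proof}
Replace the generators in $\tilde H$ by commuting variables $\theta_1,\dots,\theta_b$. The code is the kernel of the resulting matrix over the ring
\[
\mathcal O=\F_p[\theta_1,\dots,\theta_b]/(\theta_1^\ell-1,\dots,\theta_b^\ell-1).
\]
Let $d(\theta)$ be the determinant of the matrix, a polynomial of degree at most $1$ in each variable. A regular bipartite graph has a perfect matching. Distinct perfect matchings contribute distinct monomials to $d$, since their symmetric difference contains a cycle and hence an edge outside the tree. So $d\ne0$.

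Multiplication by $d$ in $\mathcal O$ is therefore injective on the span of the monomials with all exponents at most $\ell-2$. Its kernel has dimension at most $\ell^b-(\ell-1)^b\le b\ell^{b-1}$. By Cramer's rule, each of the $n$ entries of a codeword lies in this kernel. The block length is $n\ell^b$, and the bound follows.
\end{proof}

\begin{thm}\label{thm:luck}
For every prime $p$ and every $\epsilon>0$ there are a finitely generated free group $\Gamma$, an $n\times n$ matrix $\tilde H$ over $\F_p[\Gamma]$, and two residual chains $(\Lambda_j)$ and $(\Lambda_j')$ of subgroups of $p$-power index, such that
\[
\rk_{\Lambda_j}(\tilde H)\le\epsilon n\quad\text{for all } j,\qquad\qquad
\lim_{j\to\infty}\rk_{\Lambda_j'}(\tilde H)=n .
\]
Hence Conjecture~\ref{conj:luck} is false over every field of positive characteristic.
\end{thm}

\begin{proof}
Use Construction~\ref{con:avail} with $m=1$, and with $s$ so large that \eqref{eq:eps} is at most $\epsilon$. Let $\cT_j$ be the connected component of the Tanner graph of $\cC_j$ that contains the symbol $1$. It is $Q$-regular. The group $G_j$ acts on the Tanner graph by left multiplication, transitively on the symbols. So all the components are isomorphic, and the code of $\cT_j$ has rate at least $1-\epsilon$ by Theorem~\ref{thm:avail}.

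For $j\ge i\ge1$, truncation $G_j\to G_i$ maps each coset of $H_\omega$ bijectively onto a coset of $H_\omega$. It therefore induces a covering $\cT_j\to\cT_i$. If two symbols of $\cT_j$ have the same image, then left multiplication by an element of $\ker(G_j\to G_i)$ takes one to the other. This is a deck transformation. The covering is thus normal, and its deck group is a subgroup of the $p$-group $G_j$.

Define $\Gamma$, $n$ and $\tilde H$ from $\cT=\cT_1$, and let $\Lambda_j$ be the subgroup that corresponds to $\cT_j$. These subgroups are decreasing, normal and of $p$-power index. Their intersection is trivial because the girth of $\cT_j$ tends to infinity. By \eqref{eq:dictionary}, $\rk_{\Lambda_j}(\tilde H)\le\epsilon n$.

For the second chain, start with $\Lambda_1'=\Gamma$. Given $\Lambda_{j-1}'$, let $K=\Lambda_{j-1}'\cap\Lambda_j$, which is free of some finite rank $b$. Choose a power $\ell$ of $p$ with $\ell\ge jb$, and put $\Lambda_j'=K^\ell[K,K]$. This subgroup is characteristic in $K$, hence normal in $\Gamma$. It has $p$-power index and lies in $\Lambda_j$, so $(\Lambda_j')$ is a residual chain. Apply Lemma~\ref{lem:abelian} to the covering of $\cT_1$ that corresponds to $K$. With \eqref{eq:dictionary}, it gives $\rk_{\Lambda_j'}(\tilde H)\ge(1-1/j)n$.

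Finally, rank does not change under field extension, so the same matrix works over every field of characteristic $p$.
\end{proof}

\begin{note}
Both towers of coverings converge locally to the $Q$-regular tree. So the $\F_p$-rank of a sparse matrix, and the rate of a low-density parity-check code, cannot in general be estimated from neighbourhoods of bounded radius. Theorem~\ref{thm:luck} refutes the independence of the chain in Conjecture~\ref{conj:luck}. It leaves open whether the limit exists along every single chain.
\end{note}

\appendices

\section{Proof of Lemma~\ref{lem:graph}}

We count closed walks and then use a lower bound on eigenvalue multiplicities. This is the method of Sarnak and Xue \cite{SX}, in the form used in \cite{DSV}. The group $G$ acts transitively on the left vertices, so it is enough to consider walks that start at the vertex $H_1$. Since $j$ is odd, the minimal polynomial $\pi\in\F_Q[Z]$ of $\zeta$ over $\F_Q$ has degree $j$.

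\emph{Step 1: Girth.} A non-backtracking walk of length $2k>0$ from $H_1$ to itself is described by elements $a_0,b_1,a_1,\dots,b_k,a_k$ of $\F_Q$, all nonzero except possibly $a_0$ and $a_k$, such that the polynomial matrix
\[
W(Z)=u_+(a_0)\,u_-(b_1Z)\,u_+(a_1)\cdots u_-(b_kZ)\,u_+(a_k)
=\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}
\]
satisfies $W(\zeta)=I$. The entries of $W$ have degree at most $k$. The coefficient of $Z^k$ in $\gamma$ is $b_1a_1b_2\cdots a_{k-1}b_k\ne0$. Since $\pi$ divides $\gamma$, we get $k\ge j$. This proves the girth bound.

The same leading coefficient shows that no nontrivial reduced word in the two groups $u_+(\F_Q)$ and $u_-(\F_QZ)$ equals $I$. So distinct walks give distinct matrices $W$.

\emph{Step 2: Counting closed walks.} Let $j\le k\le3j$. We count the possible matrices $W$.
\begin{itemize}
\item Since $\alpha\equiv1\pmod\pi$, there are at most $Q^{k-j+1}$ choices of $\alpha$.
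\item Since $\alpha\delta-1=\beta\gamma$ is divisible by $\pi^2$, the entry $\delta$ is then determined modulo $\pi^2$. There are at most $Q^{j+1}$ choices of $\delta$.
\item If $\alpha\delta\ne1$, then $\beta$ divides a fixed nonzero polynomial of degree at most $2k$. There are at most $(Q-1)4^k$ choices of $\beta$, and $\gamma$ is determined.
\item If $\alpha\delta=1$, then $\alpha=\delta=1$ and $\beta=0$. This case contributes at most $Q^{k+1}$ matrices in all.
\end{itemize}
So there are at most $4^kQ^{k+3}$ non-backtracking walks of length $2k$ from $H_1$ to itself. This bound also holds for $0\le k<j$.

In the $Q$-regular tree, consider the walks of length $6j$ between two given vertices at distance $2k$. Such a walk has $3j-k$ steps that lead away from its endpoint, and its other steps are forced. So there are at most $2^{6j}Q^{3j-k}$ of them. Lifting walks to the tree, we find that the number of closed walks of length $6j$ at $H_1$ is at most
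\begin{equation}\label{eq:walks}
\sum_{k=0}^{3j}4^kQ^{k+3}\cdot2^{6j}Q^{3j-k}\ \le\ 2\cdot4^{6j}Q^{3j+3}.
\end{equation}

\emph{Step 3: Multiplicity.} Let $J$ be the biadjacency matrix, with rows indexed by the left vertices. The operator $JJ^{\mathsf T}$ commutes with the action of $\SL_2(\E)$ by left multiplication. An $\SL_2(\E)$-invariant function on the left vertices depends only on the coordinate $x_2$. The neighbours of any right vertex take each value of $x_2$ exactly $q$ times. So on the invariant functions, $JJ^{\mathsf T}$ has the eigenvalue $Q^2$ once and otherwise the eigenvalue $0$.

If $\lambda>0$, the eigenspace of $\lambda^2$ therefore contains a nontrivial complex representation of $\SL_2(\E)$. By the classical bound of Frobenius and Schur, such a representation has dimension at least $(|\E|-1)/2\ge Q^j/3$. There are $n/Q\le Q^{3j}$ left vertices, so \eqref{eq:walks} gives
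\[
\frac{Q^j}{3}\,\lambda^{6j}\ \le\ \operatorname{tr}\bigl((JJ^{\mathsf T})^{3j}\bigr)\ \le\ 2\cdot4^{6j}Q^{6j+3}.
\]
Hence $\lambda\le4Q^{5/6}(6Q^3)^{1/(6j)}$, which is at most $5Q^{5/6}$ for large $j$. \hfill$\square$

\end{document}
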